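# Witten's asymptotic expansion conjecture: counterexamples, and the corrected statement for all graph manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The asymptotic expansion conjecture for Witten–Reshetikhin–Turaev invariants is false for every compact, simple, simply connected gauge group, because logarithms of the level occur. For SU(2) it fails even for an integral homology sphere. With logarithms allowed, we prove the conjecture for all graph manifolds and all such groups, including the identification of the phases with Chern–Simons invariants. We also prove the original conjecture, for all such groups, for links of normal surface singularities and for Seifert manifolds with orientable base.

## 1. Introduction

Let $G$ be a compact, simple, simply connected Lie group of rank $\ell$, and $M$ a closed, connected, oriented 3-manifold. Let $Z_r(M)$ be the Witten–Reshetikhin–Turaev invariant [W1, RT] at level $k=r-h^\vee$, normalised by $Z_r(S^1\times S^2)=1$. Let $\mathrm{CS}(M)\subset\mathbb R/\mathbb Z$ be the finite set of Chern–Simons invariants of flat $G$-connections. Write $\mathbf e(x)=e^{2\pi ix}$.

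**Asymptotic expansion conjecture (AEC).** *There are Puiseux series $W_c$ such that*
$$Z_r(M)\sim\sum_{c\in \mathrm{CS}(M)}\mathbf e(cr)\,W_c(1/r)\qquad(r\to\infty).$$

This is Andersen's formulation of Witten's prediction; see [O, Conjecture 7.7], [A, Conjecture 1.1] and [H]. It is unaffected by dividing by $Z_r(S^3)$, changing the framing, or replacing $r$ by $k$. The 2025 paper [AHLMSS] calls it one of the central open problems in quantum topology. (A general proof for SU(n) is reported in [H] as a private communication. To my knowledge it has not appeared.)

### Previous results

- Jeffrey [J] treated lens spaces for SU(2) and a class of torus bundles. Hansen and Takata [HT] expanded the invariants of lens spaces for general $G$. Andersen [A] treated finite order mapping tori.
- For SU(2), building on work of Rozansky, Hansen [H] proved the AEC for Seifert manifolds whose base is orientable of positive genus, non-orientable of even genus, or $S^2$ with at most three exceptional fibres. Over $S^2$ with more exceptional fibres he found extra phases and conjectured that their coefficients vanish.
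- Andersen, Han, Li, Mistegård, Sauzin and Sun [AHLMSS] proved the SU(2) conjecture for Seifert integral homology spheres. The expansion was known from [LR]; the new point was that its phases lie in $\mathrm{CS}(M)$.
- Murakami [Mu] obtained an SU(2) expansion for negative definite plumbed manifolds. His theorem places the phases in an explicit finite set of rationals, without identifying them with Chern–Simons invariants.
- Charles and Marché [CM] treated many surgeries on torus knots and on the figure-eight knot. Andersen and Petersen [AP] treated mapping tori containing a coloured link, under hypotheses on a fixed point set. Their theorem allows logarithms in degenerate cases, but I know of no earlier closed manifold for which a logarithm was shown to occur.

### New results

Let $F$ be a torus with an open disc removed. Let $M_0$ be obtained by gluing two copies of $F\times S^1$ by the map that exchanges $\partial F$ and $S^1$. Let $Y$ be the integral homology sphere given by $+1$ surgery on the connected sum of torus knots $T_{3,5}\,\#\,T_{2,7}\,\#\,\overline{T_{2,7}}$, where the bar denotes the mirror image.

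**Theorem A.** *The AEC is false for every $G$.*

*(a) For every $G$ there are $c,C>0$ such that, for large $r$,*
$$c\,r^{\ell+\dim G/2}\log r\le Z_r(M_0)\le C\,r^{\ell+\dim G/2}(\log r)^{2\ell}.$$
*For SU(2), $Z_r(M_0)=\frac{1}{2\sqrt2\,\pi}r^{5/2}\log r+O(r^{5/2})$.*

*(b) For SU(2), $Z_r(Y)=C(r)\,r\log r+O(r)$, where $C(r)$ is periodic and not identically zero.*

A *graph manifold* is a union of Seifert manifolds glued along boundary tori. Both $M_0$ and $Y$ are graph manifolds. In this class, logarithms are the only correction needed.

**Theorem B.** *For every $G$ and every graph manifold $M$ there are an integer $J$ and series $W_{c,j}\in\mathbb C((r^{-1/2}))$ such that*
$$Z_r(M)\sim\sum_{c\in \mathrm{CS}(M)}\mathbf e(cr)\sum_{j=0}^J(\log r)^j\,W_{c,j}.$$

**Theorem C.** *If $M$ or $-M$ is given by a negative semidefinite plumbing graph, then one can take $J=0$. Hence the original AEC holds, for every $G$, for all links of normal complex surface singularities and all Seifert manifolds with orientable base.*

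Theorem C allows arbitrary genera and cycles in the graph. It also proves Hansen's vanishing conjecture. We make no claim about manifolds with hyperbolic pieces.

### Method

The plan comes from László and Szilágyi [LS]. They study a product $\prod_v(1-\mathbf t^{E_v^*})^{\delta_v-2}$ over the vertices of a plumbing graph through its coefficient functions. This expresses the Seiberg–Witten invariant by lattice point counts in polyhedra. General polyhedral theory allows many different quasipolynomials, and an exact cancellation attached to the graph shows that only one occurs.

Here the vertex factors are powers of the Weyl denominator. Passing to their coefficient functions turns $Z_r(M)$ into a lattice point count with a Gaussian weight (§5). Such counts always have expansions, but with many candidate phases (§4). An exact cancellation at each vertex removes the phases that do not come from flat connections (§6).

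The cancellation mechanism differs from that of [LS]. It is Frobenius's character formula with the heat kernel regularisation of two-dimensional gauge theory [W2, L]. The Chern–Simons calculation is in the style of Kirk and Klassen [KK].

## 2. Preliminaries

### Lie data

Let $\mathfrak t$ be the Lie algebra of a maximal torus and $\Lambda=\ker(\exp|_{\mathfrak t})$ the coroot lattice. Normalise the invariant inner product so that short coroots have squared length 2, and identify $\mathfrak t^*$ with $\mathfrak t$. Then $\Lambda$ is an even lattice and $P=\Lambda^*$ is the weight lattice.

Let $R\supset R_+$ be the roots and positive roots, $\rho$ the Weyl vector and $W$ the Weyl group. Let $\mathcal A$ be the closed fundamental alcove of $W_a=W\ltimes\Lambda$. The function
$$\Delta(x)=\prod_{\alpha\in R_+}2\sin\pi(\alpha,x)$$
is $W_a$-anti-invariant. The colours are the elements of $I_r=P\cap r\,\mathrm{int}\mathcal A$, and $\rho$ is the trivial colour. The modular data [BK] are
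$$S_{\lambda\mu}=\frac{(-i)^{|R_+|}}{|P/r\Lambda|^{1/2}}\sum_{w\in W}\operatorname{sgn}(w)\,\mathbf e\Big(\frac{(\lambda,w\mu)}r\Big),\quad
\theta_\lambda=\mathbf e\Big(\frac{|\lambda|^2-|\rho|^2}{2r}\Big),\quad
\kappa_r=\mathbf e\Big(\frac{k\dim G}{8r}\Big).$$
The matrix $S$ is unitary, and $S_{\rho\lambda}=|P/r\Lambda|^{-1/2}\Delta(\lambda/r)$.

The Chern–Simons invariant is $-\frac12\int_M\big((A,dA)+\frac13(A,[A,A])\big)$. For SU(n) this is the usual $\frac1{8\pi^2}\int_M\operatorname{Tr}(A\,dA+\frac23A^3)$. For a flat connection it equals
$$\tfrac1{12}\int_M(A,[A,A]).\tag{1}$$

### Plumbings

Let $\Gamma=(V,E)$ be a finite connected graph with no loops and at least one edge. Each vertex has a genus $g_v\ge0$, an Euler number $b_v\in\mathbb Z$ and a valency $\delta_v$. Put $\chi_v=2-2g_v-\delta_v$.

Let $F_v$ be an oriented surface of genus $g_v$ with $\delta_v+1$ discs removed. On each boundary torus of $F_v\times S^1$ use coordinates $(s,t)\in(\mathbb R/\mathbb Z)^2$, with $s$ running anticlockwise around the removed disc. For each edge, glue two tori by $(s,t)\mapsto(t,s)$. Fill the remaining torus at $v$ with $D^2\times S^1$, where $s$ is the angle on $D^2$ and $\tau=t+b_vs$ is the coordinate on $S^1$. The result is the plumbed manifold $M(\Gamma)$. Its *plumbing matrix* has the $b_v$ on the diagonal and the numbers of edges off it.

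Every graph manifold has this form (cf. [N]). Indeed, it can be cut into pieces $F\times S^1$ with $F$ orientable, since the orientable circle bundle over the Möbius band also fibres over a disc with two exceptional fibres. Any gluing map is realised by a chain of genus zero vertices, since the matrices $\left(\begin{smallmatrix}b&-1\\1&0\end{smallmatrix}\right)$ generate $SL_2(\mathbb Z)$ as a semigroup.

The TQFT gluing rules [W1, T] give the standard formula
$$Z_r(M(\Gamma))=\kappa_r^{-\sigma}\sum_{\lambda\in I_r^V}\ \prod_v\theta_{\lambda_v}^{b_v}S_{\rho\lambda_v}^{\chi_v}\prod_{vv'\in E}S_{\lambda_v\lambda_{v'}},\tag{2}$$
where $\sigma$ is the signature of the plumbing matrix.

Orient the edges. For $w\in W^E$ put $\operatorname{sgn}(w)=\prod_e\operatorname{sgn}(w_e)$ and
$$q_w(x)=\tfrac12\sum_vb_v|x_v|^2+\sum_{e:v\to v'}(x_v,w_ex_{v'}),\qquad x\in\mathfrak t^V.$$
Call a function of $r$ *elementary* if it equals $r^{n/2}\varphi(1/r)$ with $n\in\mathbb Z$ and $\varphi$ entire. The summand of (2) is $W_a$-invariant in each $x_v=\lambda_v/r$. Hence, with $\gamma$ elementary,
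$$Z_r(M(\Gamma))=\gamma(r)\sum_{w\in W^E}\operatorname{sgn}(w)\sum_{x\in(r^{-1}P/\Lambda)^V}\mathbf e(rq_w(x))\prod_v\Delta(x_v)^{\chi_v}.\tag{3}$$
Here the product is defined to be zero if some $\Delta(x_v)$ vanishes.

### Expansions

A function $u(r)$ *has an expansion* if it is asymptotic, to all orders in $1/r$, to a series
$$\sum_{c\in\mathcal C}\ \sum_{j=0}^J\ \sum_{n\le n_0}a_{c,j,n}\,\mathbf e(cr)\,r^{n/2}(\log r)^j$$
with a finite set $\mathcal C$ of *phases*. For integer $r$ the phases are taken in $\mathbb R/\mathbb Z$.

A sequence $u(r)$ is *regular at* $c$ if, for every $\phi\in C_c^\infty(0,\infty)$,
$$\sum_r\phi(r/X)\,\mathbf e(-cr)\,u(r)=O(X^{-\infty})\qquad(X\to\infty).$$
A *symbol* is a smooth function with $|s^{(j)}(r)|\le C_jr^{C-j}$ for $r\ge1$ and all $j$.

**Lemma 1.** *(i) If $s$ is a symbol and $\operatorname{dist}(c'-c,\mathbb Z)\ge\delta>0$, then $s(r)\mathbf e(c'r)$ is regular at $c$. The bounds depend only on $\phi,\delta,C$ and the $C_j$.*

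*(ii) If $u$ has an expansion and is regular at $c$, then all $a_{c,j,n}$ vanish. In particular, expansions are unique.*

*Proof.* For (i), apply Poisson summation. The $j$-th derivative of $\phi(r/X)s(r)$ has $L^1$ norm $O(X^{C+1-j})$.

For (ii), suppose $a\,r^{n/2}(\log r)^j$ is the leading nonzero term with phase $c$. By (i), the other phases contribute $O(X^{-\infty})$. So for nonzero $\phi\ge0$ the sum is asymptotic to a nonzero multiple of $X^{n/2+1}(\log X)^j$, a contradiction. ∎

A nonzero finite sum $\sum_c a_c\mathbf e(cr)$ has positive mean square over the integers. The AEC therefore implies that either $Z_r(M)=O(r^{-\infty})$, or $0<\limsup r^{-a}|Z_r(M)|<\infty$ for some $a$. The estimates in each part of Theorem A exclude both alternatives.

## 3. Proof of Theorem A(a)

The graph of $M_0$ has one edge and two vertices, each with $g_v=1$ and $b_v=0$. By (2),
$$Z_r(M_0)=\sum_{\lambda,\mu\in I_r}\frac{S_{\lambda\mu}}{S_{\rho\lambda}S_{\rho\mu}}.$$

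**The group SU(2).** Here $S_{ab}=\sqrt{2/r}\,\sin(\pi ab/r)$ for $1\le a,b<r$. We have
$$\frac{\sin(\pi ab/r)}{\sin(\pi a/r)}=\sum_{j=1-b,\,3-b,\,\dots,\,b-1}\cos(\pi aj/r).$$
Summing over $a$ gives $r-b$ for odd $b$ and $0$ for even $b$. Thus
$$Z_r(M_0)=\sqrt{r/2}\sum_{b<r,\ b\text{ odd}}\frac{r-b}{\sin(\pi b/r)}.$$
Since $(1-x)/\sin\pi x=1/(\pi x)+O(1)$ on $(0,1)$, the stated asymptotic follows.

**General $G$.** Let $d_\mu=S_{\rho\mu}/S_{\rho\rho}$. By Verlinde's formula, the fusion matrix $N_\mu$ has eigenvalues $S_{\lambda\mu}/S_{\rho\lambda}$. Its entries are nonnegative integers, and its spectral radius is $d_\mu\ge1$. So $Z_r(M_0)=U/S_{\rho\rho}$, where
$$U=\sum_\mu\frac{\operatorname{tr}N_\mu}{d_\mu}=\sum_{\lambda,\mu}\frac{S_{\lambda\mu}}{S_{\rho\rho}\,d_\lambda d_\mu}.\tag{4}$$
Each term of the last sum has modulus at most 1. Since $S_{\rho\rho}\asymp r^{-\dim G/2}$, we must show
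$$r^\ell\log r\ll U\ll r^\ell(\log r)^{2\ell}.$$

*Lower bound.* Let $m_\mu$ be the weight multiplicity function of the irreducible representation $L_\mu$ with highest weight $\mu-\rho$. The Kac–Walton formula says
$$(N_\mu)_{\lambda\lambda}=\sum_{w\in W\ltimes r\Lambda}\operatorname{sgn}(w)\,m_\mu(w\lambda-\lambda).$$
If $\lambda$ is farther than $|\mu|$ from the boundary of $r\mathcal A$, only $w=1$ contributes. So for a small fixed $\delta$ and $|\mu|\le\delta r$ we have $\operatorname{tr}N_\mu\gg r^\ell m_\mu(0)$.

If $\mu-\rho$ lies in the root lattice, the zero weight has the largest multiplicity. There are $O(|\mu|^\ell)$ weights, so
$$m_\mu(0)\gg|\mu|^{-\ell}\dim L_\mu\ge|\mu|^{-\ell}d_\mu.$$
The sum of $|\mu|^{-\ell}$ over these $\mu$ is $\gg\log r$, which gives the lower bound.

*Upper bound.* Put $a_\alpha=\operatorname{dist}((\alpha,\lambda),r\mathbb Z)\in\frac16\mathbb Z_{>0}$. Then $d_\lambda^2\asymp\prod_{\alpha\in R}a_\alpha$.

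Let $\mathsf h$ be the Coxeter number. A Coxeter element has $\ell$ orbits on $R$, each of size $\mathsf h$, and they have linearly independent representatives [B, VI.1.11, Proposition 33]. So $R$ is a disjoint union of $\mathsf h$ bases of $\mathfrak t$.

If $d_\lambda<2t$, the product of the $a_\alpha$ over one of these bases is $O(t^{2/\mathsf h})$. These $\ell$ numbers determine $\lambda$ up to boundedly many choices. The number of $\ell$-tuples of positive integers with product at most $X$ is at most $X(1+\log X)^{\ell-1}$. Therefore $\Omega_t=\{\lambda:t\le d_\lambda<2t\}$ satisfies
$$|\Omega_t|\ll t^{2/\mathsf h}(\log r)^{\ell-1}.$$

We bound the part of (4) over $\Omega_t\times\Omega_{t'}$ in two ways, termwise and by the unitarity of $S$. Since $\dim G=\ell(\mathsf h+1)$, this part is
$$\ll\min\Big\{|\Omega_t||\Omega_{t'}|,\ \ r^{\ell(\mathsf h+1)/2}\frac{\sqrt{|\Omega_t||\Omega_{t'}|}}{tt'}\Big\}.$$
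Use the first bound if $tt'\le r^{\ell\mathsf h/2}$ and the second otherwise. Either way we get $O(r^\ell(\log r)^{2\ell-2})$. There are $O((\log r)^2)$ dyadic pairs $(t,t')$. ∎

## 4. Gauss sums over polyhedra

In this section $q$ is a real polynomial of degree at most two. We call it *semidefinite* if its Hessian is.

**Lemma 2.** *Let $\Pi\subset\mathbb R^d$ be a compact convex $d$-dimensional polytope and $a\in C^\infty(\mathbb R^d)$. Then $I_a(r)=\int_\Pi a\,\mathbf e(rq)$ has an expansion as $r\to\infty$ through real values. Its phases are critical values of $q$ on the affine spans of faces of $\Pi$, and one can take $J=d$. If $q$ is semidefinite, one can take $J=0$.*

*Proof.* We use induction on $d$, the case $d=0$ being trivial. For a smooth vector field $\xi$, the divergence theorem gives
$$\int_\Pi(\operatorname{div}\xi+2\pi ir\,\xi q)\,\mathbf e(rq)=\sum_F\int_F(\xi,n_F)\,\mathbf e(rq),\tag{5}$$
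where $F$ runs over the facets and $n_F$ is the outer normal. By induction, the right side has an expansion.

Suppose the Hessian is degenerate. Choose a constant field $\xi_0\ne0$ for which $\xi_0q=\beta$ is constant. If $\beta=0$, solve $\xi_0b=a$ and apply (5) to $b\xi_0$. If $\beta\ne0$, apply (5) to $\xi=a\xi_0/\beta$. This expresses $I_a$ through facet integrals and $r^{-1}I_{\operatorname{div}\xi}$, and iteration gives the expansion.

Suppose the Hessian is nondegenerate. After translating and subtracting a constant, $q$ is homogeneous. By Hadamard's lemma, $a=a(0)+\xi q$ for some smooth $\xi$. Iterating (5) therefore reduces the problem to $a=1$.

For the Euler field, (5) reads
$$\frac{d}{dr}\big(r^{d/2}I_1(r)\big)=\tfrac12r^{d/2-1}\sum_Fh_F\int_F\mathbf e(rq),$$
where $h_F$ is the signed distance from $0$ to the span of $F$. Integrate the expansion of the right side term by term, using integration by parts when the phase is nonzero. The result is again an expansion. The power of the logarithm increases only for terms $r^{-1}(\log r)^j$ of phase zero.

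Finally, suppose $q$ is definite. If $h_F\neq0$, then $q$ has no zero on the span of $F$. So the phase zero does not occur on the right, and no logarithm is created. ∎

**Proposition 3.** *Let $X_r\subset\mathbb Z^d$ be defined by finitely many inequalities $l_i(n)\le\alpha_ir+\alpha_i'$, where the $l_i$ are integral linear forms and $\alpha_i,\alpha'_i\in\mathbb Z$. Let $a\in C_c^\infty(\mathbb R^{d+1})$. Then*
$$\sum_{n\in X_r}a(n/r,1/r)\,\mathbf e(rq(n/r))$$
*has an expansion. If $q$ is semidefinite, it has no logarithms.*

*Proof.* **Reduction to an orthant.** By a partition of unity, assume that $n/r$ is confined to a small neighbourhood of a point $x_0$. If some $l_i(x_0)>\alpha_i$, the sum vanishes for large $r$. Inequalities with $l_i(x_0)<\alpha_i$ can be dropped. Choose a rational point $x_1$ with $l_i(x_1)=\alpha_i$ for all remaining $i$.

Fix $r$ modulo a denominator of $x_1$. This is harmless, since the indicator function of a residue class is a combination of functions $\mathbf e(cr)$. Then $n-rx_1$ runs over the points of a fixed coset of $\mathbb Z^d$ in a fixed rational polyhedron.

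Such a set is semilinear. By [I], it is a finite disjoint union of sets $u+\beta(\mathbb Z_{\ge0}^l)$, with $\beta$ an injective integral linear map. On one of them,
$$rq(n/r)=rq(x_1+\beta j/r)+\text{a polynomial in }(j/r,1/r),\qquad j\in\mathbb Z_{\ge0}^l.$$
Absorb the polynomial into the amplitude, and expand the amplitude in its last variable by Taylor's theorem. We are reduced to sums
$$\sum_{j\in\mathbb Z^l_{\ge0}}a(j/r)\,\mathbf e(rq(j/r)),\qquad a\in C_c^\infty(\mathbb R^l).\tag{6}$$
These substitutions preserve semidefiniteness.

**Passage to an integral.** Subtracting an integral linear form from $q$ does not change (6). After another partition of unity, we may thus assume $|\partial_iq|<1$ on $\operatorname{supp}a$ for all $i$.

For $b\in C_c^\infty$, Taylor's theorem gives, uniformly in $x$,
$$\int_{[0,1]^l}b(x+s/r)\,\mathbf e(rq(x+s/r))\,ds\sim\mathbf e(rq(x))\sum_{m\ge0}r^{-m}(L_mb)(x).$$
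The $L_m$ are differential operators. The operator $L_0$ is multiplication by $\prod_i\int_0^1\mathbf e(s\,\partial_iq)\,ds$, which does not vanish on $\operatorname{supp}a$.

So we can solve $(\sum r^{-m}L_m)(\sum r^{-m}b_m)=a$ recursively, with each $b_m$ supported in $\operatorname{supp}a$. Now sum over $x=j/r$. The cubes tile the orthant and only $O(r^l)$ of them contribute. For every $N$, (6) therefore equals
$$\sum_{m<N}r^{l-m}\int_{\mathbb R^l_{\ge0}}b_m\,\mathbf e(rq)+O(r^{l-N}).$$
Apply Lemma 2 to a large cube. ∎

## 5. Existence of the expansion

**Proposition 4.** *The sequence $Z_r(M(\Gamma))$ has an expansion. If the plumbing matrix is negative semidefinite, it has no logarithms.*

*Proof.* **The coefficient function.** If $\zeta^n=1$, then
$$\sum_{j=0}^{n-1}\Big(\frac{n-1}{2n}-\frac jn\Big)\zeta^j=\begin{cases}(1-\zeta)^{-1},&\zeta\ne1,\\0,&\zeta=1.\end{cases}\tag{7}$$
Fix $N\geq 1$ with $N(P,P)\subset\mathbb Z$. Write $\Delta^{\chi_v}=\Delta^3\cdot(\Delta^{-1})^{3-\chi_v}$, and note that $3-\chi_v\ge1$. We have
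$$\Delta(x)^{-1}=i^{|R_+|}\,\mathbf e(-(\rho,x))\prod_{\alpha\in R_+}\big(1-\mathbf e(-(\alpha,x))\big)^{-1}.$$
Apply (7), with $n=Nr$, to each factor in the denominator. For all $x\in r^{-1}P^V$, including the points where some $\Delta(x_v)=0$, we get
$$\prod_v\Delta(x_v)^{\chi_v}=\sum_\mu c_\mu\sum_{j\in\{0,\dots,Nr-1\}^d}p(j/r,1/r)\,\mathbf e((Lj+\mu,x)).\tag{8}$$
Here $\mu$ runs over a finite subset of $P^V$, $p$ is a polynomial, and $L:\mathbb Z^d\to P^V$ is linear. None of $c_\mu,p,L$ depends on $r$.

Insert (8) into (3), and let $x$ run over a half-open fundamental parallelepiped of $\Lambda^V$. For each $w$ and $\mu$, the sum over $(rx,j)$ has the form treated in Proposition 3. This proves the first assertion.

**The semidefinite case.** By Cauchy–Schwarz,
$$2q_w(x)\le\sum_vb_v|x_v|^2+2\sum_{vv'\in E}|x_v||x_{v'}|\le0.$$
So $q_w(x)=\frac12(Bx,x)$, where $B$ is symmetric, semidefinite and preserves $\Lambda^V$. Let $B^+$ be the inverse of $B$ on $\operatorname{im}B$, extended by zero on $\ker B$. Put $n=\dim\mathfrak t^V$.

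For $\eta\in P^V$ and $\eta_m=\eta+rm$, Gauss sum reciprocity takes the form
$$\sum_{x\in(r^{-1}P/\Lambda)^V}\mathbf e\big(rq_w(x)+(\eta,x)\big)=c_B\,r^{n-\frac12\operatorname{rk}B}\sum_{\substack{m\in\Lambda^V/B\Lambda^V\\ \eta_m\in\operatorname{im}B}}\mathbf e\Big(-\frac{(B^+\eta_m,\eta_m)}{2r}\Big),\tag{9}$$
with $c_B$ independent of $r$ and $\eta$.

To prove (9), multiply the summand on the left by $\delta^{n/2}e^{-\pi\delta|x|^2}$ and sum over all of $r^{-1}P^V$. As $\delta\to0$, this tends to a constant times the left side. By Poisson summation, it also equals a constant times
$$r^n\delta^{n/2}\det(\delta-irB)^{-1/2}\sum_{m\in\Lambda^V}\exp\big(-\pi((\delta-irB)^{-1}\eta_m,\eta_m)\big).$$
The projections of the $\eta_m$ to $\ker B$ lie in a lattice, so the terms with nonzero projection vanish in the limit. On $\operatorname{im}B$,
$$(\delta-irB)^{-1}=iB^+/r+\delta(B^+/r)^2+O(\delta^2).$$
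The first term gives the summand on the right of (9), which is $B\Lambda^V$-periodic in $m$. On each coset of $B\Lambda^V$, the second term gives a Riemann sum for a Gaussian integral that is independent of $r$. This proves (9).

Now take $\eta=Lj+\mu$. Since $\eta/r$ is bounded, the projection of $m$ to $\ker B$ is bounded. Also, $B\Lambda^V$ has finite index in $\Lambda^V\cap\operatorname{im}B$. So only a fixed finite set of classes $m$ can occur.

For each such class, the condition $\eta_m\in\operatorname{im}B$ is a system of integral affine equations in $(j,r)$. Up to a polynomial in $(j/r,1/r)$, the phase is $rq(j/r)$, where
$$q(u)=-\tfrac12\big(B^+(Lu+m),Lu+m\big).$$
This is semidefinite, so Proposition 3 gives an expansion without logarithms. ∎

## 6. The phases are Chern–Simons invariants

### 6.1 Cancellation at one vertex

Fix $y\in\mathcal A$ and put $R_y=\{\alpha\in R:(\alpha,y)\in\mathbb Z\}$. This is the root system of the centraliser $\mathfrak g_y$ of $\exp y$. Let $W_y$ be its Weyl group and $\Lambda_y$ its coroot lattice. The stabiliser of $y$ in $W_a$ consists of the maps $y+\xi\mapsto y+u\xi$ with $u\in W_y$.

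The simply connected group with Lie algebra $\mathfrak g_y$ is $H_y=\mathfrak z\times K$, where $\mathfrak z$ is the centre of $\mathfrak g_y$ and $K$ is compact and semisimple. Write $\operatorname{Exp}$ for its exponential map. Put
$$P_y=\{\nu\in\mathfrak t:(\nu,\Lambda_y)\subset\mathbb Z\}=\mathfrak z\oplus P_K,$$
where $P_K$ is the weight lattice of $K$. The group $P_y$ contains both $P$ and $y$. Give it the product of Lebesgue measure and counting measure. Define
$$\varpi_y(\nu)=\prod_{\alpha\in R_y\cap R_+}(\alpha,\nu),\qquad \mathsf A_\nu(z)=\sum_{u\in W_y}\operatorname{sgn}(u)\,\mathbf e((u\nu,z)).$$

Fix $g$ and $\delta$. Let $z_0\in\mathfrak t$ satisfy $(R_y,z_0)\subset\mathbb Z$, so that $\operatorname{Exp}z_0$ is central. Let $z=(z_1,\dots,z_\delta)\in\mathfrak t^\delta$. Call $(z_0;z)$ *solvable* if the equation
$$\operatorname{Exp}(z_0)\prod_{j=1}^g[a_j,a_j']\prod_{i=1}^\delta k_i\operatorname{Exp}(z_i)k_i^{-1}=1\tag{10}$$
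has a solution $a_j,a'_j,k_i\in H_y$. For real $r\ge1$ put
$$\Theta_r(z_0;z)=\int_{\nu\in P_y,\ \varpi_y(\nu)\ne0}e^{-\pi|\nu|^2/r^2}\,\varpi_y(\nu)^{2-2g-\delta}\,\mathbf e((\nu,z_0))\prod_{i=1}^\delta\mathsf A_\nu(z_i)\,d\nu.$$

**Lemma 5.** *(i) $\Theta_r(z_0;z)$ is a symbol in $r$, uniformly in $(z_0;z)$. Moreover,*
$$|\Theta_r(z_0;z)|\le Cr^C\exp\big(-\pi r^2|\mathrm{pr}_{\mathfrak z}(z_0+\dots+z_\delta)|^2\big).$$

*(ii) If $(z_0;z)$ is not solvable, then $\Theta_r(z_0;z')=O(r^{-\infty})$ uniformly for $z'$ near $z$.*

*Proof.* On the domain of integration, $|\varpi_y|$ is bounded below and grows polynomially. Differentiating the Gaussian gives the symbol estimates.

The integral is the product of an integral over $\mathfrak z$ and a sum over $P_K$. The first factor equals
$$r^{\dim\mathfrak z}\exp\big(-\pi r^2|\mathrm{pr}_{\mathfrak z}(z_0+\dots+z_\delta)|^2\big),$$
and the second is bounded by a power of $r$. This proves (i). It also proves (ii) when the $\mathfrak z$-component of (10) fails.

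In the second factor the summand is $W_y$-invariant, so we may sum over strictly dominant $\nu$. Let $\mathrm{ch}_\nu$ and $n_\nu$ be the character and dimension of the representation of $K$ with highest weight $\nu-\rho_K$. Project all $z_i$ to the Lie algebra of $K$. Weyl's formulas give
$$\varpi_y(\nu)=\varpi_y(\rho_K)\,n_\nu,\qquad\mathsf A_\nu(z_i)=\mathsf A_{\rho_K}(z_i)\,\mathrm{ch}_\nu(\operatorname{Exp}z_i).$$

Let $\omega:K^{2g+\delta}\to K$ be the $K$-component of the left side of (10). Schur orthogonality gives Frobenius's formula
$$\int_{K^{2g+\delta}}\mathrm{ch}_\nu\circ\omega=\mathbf e((\nu-\rho_K,z_0))\,n_\nu^{1-2g-\delta}\prod_i\mathrm{ch}_\nu(\operatorname{Exp}z_i).$$
So the second factor is a constant times
$$\mathbf e((\rho_K,z_0))\prod_i\mathsf A_{\rho_K}(z_i)\int_{K^{2g+\delta}}p_r\circ\omega,\qquad p_r=\sum_\nu n_\nu e^{-\pi|\nu|^2/r^2}\mathrm{ch}_\nu.$$

The function $p_r$ is $e^{-\pi|\rho_K|^2/r^2}$ times the heat kernel of $K$ at time $1/(4\pi r^2)$. It is therefore $O(r^{-\infty})$, uniformly outside any neighbourhood of $1$. If $\omega$ omits the value $1$, then by compactness it omits a fixed neighbourhood of $1$ for all $z'$ near $z$. This proves (ii). ∎

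### 6.2 Solvable data give flat connections

Let $M=M(\Gamma)$, $y\in\mathcal A^V$ and $w\in W^E$. An edge $e:v\to v'$ has a half-edge $h$ at $v$ and a half-edge $h'$ at $v'$. Put
$$z_h=w_ey_{v'},\qquad z_{h'}=w_e^{-1}y_v.$$
Write $z^v$ for the tuple of the $z_h$ with $h$ at $v$.

**Lemma 6.** *Let $m\in\Lambda^V$. Suppose that for every $v$ the tuple $(b_vy_v+m_v;z^v)$ is solvable in $H_{y_v}$ with $g=g_v$. Then*
$$c_m:=q_w(y)+\sum_v(y_v,m_v)\in\mathrm{CS}(M).$$

*Proof.* We build a flat connection piece by piece and evaluate (1).

*The pieces $F_v\times S^1$.* Drop the index $v$ and put $z_0=by+m$. A solution of (10) defines a flat $H_y$-bundle on $F$. Since $H_y$ is connected and simply connected, trivialisations near $\partial F$ extend over $F$. So there is a flat form $B\in\Omega^1(F,\mathfrak g_y)$ equal to $z_i\,ds$ near the $i$-th boundary circle, for $0\le i\le\delta$. Put
$$A=\operatorname{Ad}(\exp(-ty))B+y\,dt.$$
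This is periodic in $t$, because $\exp y$ centralises $\mathfrak g_y$. It is flat, because locally it is a gauge transform of $B$. Near the boundary it equals $z_i\,ds+y\,dt$. We have
$$(A,[A,A])=3(y,[B,B])\wedge dt=-6(y,dB)\wedge dt.$$
The coordinate $s$ runs against the boundary orientation of $F$. By Stokes's theorem, this piece contributes $\frac12(y,z_0+\dots+z_\delta)$ to (1).

*The solid tori.* Near the boundary of the solid torus, $A=m\,ds+y\,d\tau$. Since $G$ is simply connected, there is a map $k:D^2\to G$ equal to $\exp(sm)$ near $\partial D^2$. Extend $A$ by the flat form
$$\operatorname{Ad}(k^{-1})y\,d\tau+k^{-1}dk.$$
With $\beta=dk\,k^{-1}$, we have
$$(A,[A,A])=3(y,[\beta,\beta])\wedge d\tau=6(y,d\beta)\wedge d\tau.$$
The contribution is $\frac12(y,m)$.

*The edges.* For $e:v\to v'$, use the coordinates of the piece at $v$. The two boundary forms are
$$A_0=w_ey_{v'}\,ds+y_v\,dt\qquad\text{and}\qquad w_e^{-1}A_0.$$
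Choose a path $k$ in $G$ from $1$ to a representative of $w_e$, constant near its ends. Insert a collar carrying the flat form $\operatorname{Ad}(k^{-1})A_0+k^{-1}dk$. It contributes zero, since $[A_0,A_0]=0$.

The total is
$$\sum_v\Big(\tfrac12b_v|y_v|^2+(y_v,m_v)+\tfrac12\sum_{h\text{ at }v}(y_v,z_h)\Big)=c_m.\qquad∎$$

### 6.3 All other phases cancel

**Proposition 7.** *If $c\notin\mathrm{CS}(M)$, then $Z_r(M)$ is regular at $c$.*

*Proof.* **Step 1: localisation.** For a smooth $W_a^V$-invariant function $f$ on $\mathfrak t^V$, let $Z_r[f]$ be (3) with the factor $f(x)$ inserted. Fix $y\in\mathcal A^V$. By a partition of unity, it suffices to find $\varepsilon>0$ such that $Z_r[f]$ is regular at $c$ whenever $f$ is supported in the $W_a^V$-translates of the ball $|x-y|<\varepsilon$.

For small $\varepsilon$, these translates are pairwise equal or disjoint. Up to a constant factor, we may then sum over the one ball. Write
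$$x=y+\xi,\qquad\nu=r\xi\in P^V-ry.$$
Near $\xi_v=0$, the quotient $\Delta(y_v+\xi_v)/\varpi_{y_v}(\xi_v)$ is smooth, nonzero and $W_{y_v}$-invariant. Define
$$\tilde f(\xi)=f(y+\xi)\,e^{\pi|\xi|^2}\prod_v\Big(\frac{\Delta(y_v+\xi_v)}{\varpi_{y_v}(\xi_v)}\Big)^{\chi_v}$$
for $|\xi|<\varepsilon$, and $\tilde f=0$ elsewhere. This function is smooth and invariant under $\prod_vW_{y_v}$.

**Step 2: antisymmetrisation.** At points of $r^{-1}P$, each edge factor
$$\sum_{w_e}\operatorname{sgn}(w_e)\,\mathbf e(r(x_v,w_ex_{v'}))$$
is $W_a$-anti-invariant in each argument. For each half-edge $h$, at the vertex $v=v(h)$, we may therefore replace the corresponding argument by $y_v+u_h\xi_v$, multiply by $\operatorname{sgn}(u_h)$, and average over $u_h\in W_{y_v}$.

Let $\mathcal H$ be the set of half-edges, and put $u\xi=(u_h\xi_{v(h)})_h\in\mathfrak t^{\mathcal H}$. Choose one half-edge $h(v)$ at each vertex. For $\zeta\in\mathfrak t^{\mathcal H}$ define
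$$Q_w(\zeta)=\tfrac12\sum_vb_v|\zeta_{h(v)}|^2+\sum_{e=(h,h')}(\zeta_h,w_e\zeta_{h'}),\qquad a(\zeta)=\psi(\zeta)\,\tilde f\big((\zeta_{h(v)})_v\big).$$
Here $\psi$ is a smooth cutoff that equals 1 where all $|\zeta_h|\le\varepsilon$ and is supported where all $|\zeta_h|<2\varepsilon$.

Expand the quadratic phases around $y$. Then $Z_r[f]$ is a sum over $w\in W^E$ of elementary multiples of
$$\begin{aligned}\mathbf e(rq_w(y))\sum_\nu{}'\ &\prod_v\Big[e^{-\pi|\nu_v|^2/r^2}\,\varpi_{y_v}(\nu_v)^{\chi_v}\,\mathbf e((\nu_v,b_vy_v))\Big]\\
\times\sum_u\ &\prod_h\Big[\operatorname{sgn}(u_h)\,\mathbf e((u_h\nu_{v(h)},z_h))\Big]\,a(u\xi)\,\mathbf e(rQ_w(u\xi)).\end{aligned}\tag{11}$$
The prime excludes the zeros of the $\varpi_{y_v}$. From now on, fix $w$.

**Step 3: separation of the vertices.** With $n=\dim\mathfrak t^{\mathcal H}$, Fourier inversion gives
$$a(\zeta)\,\mathbf e(rQ_w(\zeta))=r^n\int J_r(\eta)\,\mathbf e(r(\zeta,\eta))\,d\eta,$$
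where
$$J_r(\eta)=\int a(\zeta)\,\mathbf e\big(r[Q_w(\zeta)-(\zeta,\eta)]\big)\,d\zeta.$$
Use this at $\zeta=u\xi$. The factor $\mathbf e(r(u\xi,\eta))$ simply replaces $z_h$ by $z_h+\eta_h$. So (11) equals
$$r^n\,\mathbf e(rq_w(y))\int J_r(\eta)\prod_vT_v(r,\eta)\,d\eta,$$
where
$$T_v=\sum_{\nu\in P-ry_v}\!\!{}'\ \ e^{-\pi|\nu|^2/r^2}\,\varpi_{y_v}(\nu)^{\chi_v}\,\mathbf e((\nu,b_vy_v))\prod_{h\text{ at }v}\mathsf A_\nu(z_h+\eta_h).$$

Each $T_v$ is bounded by a power of $r$, uniformly in $\eta$. On $\operatorname{supp}a$ we have $|\nabla Q_w|\le C_1\varepsilon/2$, with $C_1$ independent of $\varepsilon$. For $|\eta|\ge C_1\varepsilon$, integration by parts gives $J_r(\eta)=O((r|\eta|)^{-\infty})$. We may thus restrict to $|\eta|\le C_1\varepsilon$, with error $O(r^{-\infty})$.

**Step 4: cancellation.** The group $P$ is discrete and cocompact in $P_{y_v}$, and its annihilator is $\Lambda/\Lambda_{y_v}$. Poisson summation gives
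$$T_v=\text{const}\cdot\sum_{m_v\in\Lambda/\Lambda_{y_v}}\mathbf e(r(y_v,m_v))\,\Theta_r(b_vy_v+m_v;\,z^v+\eta^v).$$

The projection $\Lambda/\Lambda_{y_v}\to\mathfrak z$ has finite kernel and discrete image. By Lemma 5(i), the $m_v$ outside a fixed finite set contribute $O(r^{-\infty})$ in total, uniformly for $|\eta|\le1$. By Lemma 5(ii), for small $\varepsilon$ we may also discard those $m_v$ in this finite set for which $(b_vy_v+m_v;z^v)$ is not solvable.

Up to $O(r^{-\infty})$, the sequence $Z_r[f]$ is now a finite sum of terms
$$\int_{|\eta|\le C_1\varepsilon}\int a(\zeta)\,s(r,\eta)\,\mathbf e\big(r[c_m+Q_w(\zeta)-(\zeta,\eta)]\big)\,d\zeta\,d\eta.$$
Here $s$ is a symbol in $r$, uniformly in $\eta$, by Lemma 5(i). By Lemma 6, $c_m\in\mathrm{CS}(M)$, so $c_m\ne c$.

On the domain of integration, $Q_w(\zeta)-(\zeta,\eta)=O(\varepsilon^2)$. For small $\varepsilon$, the expression in square brackets therefore stays a fixed distance from $c$ modulo 1. By Lemma 1(i), each term is regular at $c$. ∎

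**Proof of Theorems B and C.** Proposition 4 gives the expansion, without logarithms in the semidefinite case. Proposition 7 and Lemma 1(ii) show that its phases lie in $\mathrm{CS}(M)$. Reversing the orientation conjugates $Z_r$ and negates $\mathrm{CS}(M)$.

The link of a normal surface singularity is plumbed along a good resolution graph, which is negative definite. A Seifert manifold with orientable base can be oriented to have rational Euler number at most zero. Its star-shaped graph, with weights at most $-2$ on the legs, is then negative semidefinite [N]. If a graph has no edge, blow up once; this preserves negative semidefiniteness. ∎

## 7. Proof of Theorem A(b)

Let $G=\mathrm{SU}(2)$. The colours are $a=1,\dots,r-1$, and $\theta_a=\mathbf e((a^2-1)/4r)$. Put $x=a/r$.

Let $J_K(a)$ be the zero-framed coloured Jones invariant of a knot $K$, normalised to be 1 on the unknot. It is multiplicative under connected sum and is conjugated by taking the mirror image. The invariant of $+1$ surgery on $K$ is
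$$\kappa_r^{-1}\,\frac2r\sum_a\sin^2(\pi x)\,\theta_aJ_K(a).$$

For $N=pq\in\{14,15\}$, the formula of Rosso–Jones and Morton [Mo] reads
$$\theta_a^N\sin(\pi x)\,J_{T_{p,q}}(a)=\sum_{|n|<a,\ n\not\equiv a\ (2)}\mathbf e\Big(\frac{Nn^2+2qn}{4r}\Big)\sin\frac{\pi(pn+1)}r=:iH_N(a).$$
Hence $Z_r(Y)=(c_0+O(1/r))\,T/r$ with $c_0\ne0$, where
$$T=\sum_{a=1}^{r-1}\mathbf e\Big(-\frac{14a^2}{4r}\Big)\frac{H_{15}(a)\,H_{14}(a)\,\overline{H_{14}(a)}}{\sin\pi x}.\tag{12}$$

**A uniform approximation of $H_N$.** Put $g_N(u)=\sin(\pi pu)\sin(\pi qu)$. Replace $pn+1$ by $pn$, at total cost $O(1)$, and pair $n$ with $-n$. This gives
$$H_N(a)=2\sum_{0<n<a,\ n\not\equiv a\ (2)}g_N(n/r)\,\mathbf e(Nn^2/4r)+O(1).$$
Detect the parity of $n$ with $(-1)^n$, and apply van der Corput's truncated Poisson formula [IK, Ch. 8]. The derivative of the phase and the variation of the amplitude are bounded, so
$$H_N(a)=\sum_{m=0}^N(-1)^{m(a+1)}\,r\int_0^xg_N(u)\,\mathbf e\Big(r\Big[\frac{Nu^2}4-\frac{mu}2\Big]\Big)du+O(1).$$

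One integration by parts replaces $g_N(u)$ by $g_N(m/N)$ with error $O(1)$. This removes the terms $m=0$ and $m=N$. In the others, moving the lower limit to $-\infty$ also costs $O(1)$. The Fresnel integral satisfies
$$r\int_{-\infty}^t\mathbf e\Big(\frac{rNu^2}4\Big)du=\mathbf e(\tfrac18)\sqrt{\tfrac{2r}N}\,1_{t>0}+\frac{\mathbf e(rNt^2/4)}{\pi iNt}\,1_{|t|\ge r^{-1/2}}+O\Big(\frac{\sqrt r}{(1+\sqrt r|t|)^3}\Big).$$
Completing the square, we obtain
$$H_N=\sqrt r\,\mathsf s_N+\mathbf e(Na^2/4r)\,\mathsf p_N+E_N,\tag{13}$$
where
$$\mathsf s_N=\mathbf e(\tfrac18)\sqrt{\tfrac2N}\sum_{0<m<Nx}(-1)^{m(a+1)}g_N(\tfrac mN)\,\mathbf e\Big(-\frac{rm^2}{4N}\Big),$$
$$\mathsf p_N=\sum_{\substack{0<m<N\\|x-m/N|\ge r^{-1/2}}}\frac{(-1)^mg_N(m/N)}{\pi i(Nx-m)},\qquad |E_N|\ll1+\sum_{0<m<N}\frac{\sqrt r}{(1+\sqrt r|x-m/N|)^3}.$$

These formulas give the following estimates.

- All three terms of (13) are $O(\sqrt r)$.
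- We have $\sum_a|E_N|=O(r)$ and $\sum_a|\mathsf p_N|^2=O(r^{3/2})$.
- On each parity class of $a$, the total variation of $\mathsf s_N$ is $O(1)$, and that of $\mathsf p_N$ is $O(\sqrt r)$.

**The error terms.** For $x\notin[\frac1{28},\frac{27}{28}]$ we have $\mathsf s_{14}=0$. Indeed, either the sum is empty, or its terms $m$ and $14-m$ cancel. So $H_{14}=O(1)$ there, and this range contributes $O(r^{3/2}\log r)$ to $T$.

On the remaining range $1/\sin\pi x$ is smooth. Insert (13) into (12) and multiply out. The terms containing some $E_N$, or at least two factors $\mathsf p_N$, sum to $O(r^2)$ in absolute value.

For a fixed integer $n\ne0$, the second derivative test [IK, Ch. 8] gives $\sum\mathbf e(na^2/4r)=O(\sqrt r)$ over a parity class in any subinterval of $[1,r]$. Four terms of the product remain:

| Term | Value of $n$ |
|---|---|
| $r^{3/2}\,\mathsf s_{15}\,\mathsf s_{14}\,\overline{\mathsf s_{14}}$ | $-14$ |
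| $r\,\mathsf p_{15}\,\mathsf s_{14}\,\overline{\mathsf s_{14}}$ | $1$ |
| $r\,\mathsf s_{15}\,\mathsf s_{14}\,\overline{\mathsf p_{14}}$ | $-28$ |
| $r\,\mathsf s_{15}\,\mathsf p_{14}\,\overline{\mathsf s_{14}}$ | $0$ |

By partial summation, the first three contribute $O(r^2)$. Therefore
$$T=r\sum_a\frac{\mathsf s_{15}\,\overline{\mathsf s_{14}}}{\sin\pi x}\,\mathsf p_{14}+O(r^2).$$

**The main term.** Let $\Phi$ be a piecewise smooth function with jump $[\Phi]$ at $x_0\in(0,1)$. Summing over one parity class of $a$,
$$\sum_{|x-x_0|\ge r^{-1/2}}\frac{\Phi(x)}{x-x_0}=\tfrac14[\Phi]\,r\log r+O(r).$$
Apply this at $x_0=m/14$, where $\mathsf s_{15}$ is continuous and $\overline{\mathsf s_{14}}$ jumps by its $m$-th term.

Only odd $m$ contribute, since $g_{14}(m/14)=\sin(\pi m/7)\sin(\pi m/2)$. At $x_0$, the sum defining $\mathsf s_{15}$ runs over the indices $l\le m$. Adding the two parity classes keeps only those with $l\equiv m\pmod 2$. So $Z_r(Y)=C(r)\,r\log r+O(r)$, where $C(r)$ is a nonzero constant times
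$$\sum_{\substack{1\le l\le m\le13\\ l,m\text{ odd}}}\frac{\sin^2(\pi m/7)}{\sin(\pi m/14)}\,\sin\frac{\pi l}3\,\sin\frac{\pi l}5\ \mathbf e\Big(r\,\frac{15m^2-14l^2}{840}\Big).$$

In this range, $15m^2-14l^2\equiv1\pmod{840}$ holds exactly for $(m,l)=(1,1)$, $(13,1)$ and $(13,11)$. The last two terms cancel, and the first is nonzero. So the Fourier coefficient of $C$ at the frequency $1/840$ is nonzero. ∎
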